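\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Curvature blow-up in Gowdy spacetimes with axes]
{Axis Asymptotics and Generic Curvature Blow-up in Gowdy Spacetimes on $S^3$, $S^2\times S^1$ and Lens Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for an open and dense set of smooth vacuum Gowdy data on
$S^3$, $S^2\times S^1$ or a lens space, the Kretschmann scalar is
unbounded in both time directions along every inextendible causal curve.
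No polarization or smallness is assumed. This extends Ringstr\"om's
curvature blow-up theorem from $T^3$ to the remaining Gowdy topologies.
The main step is a description of the four corners where the rotation
axes meet the singularities. Along an axis the Kasner exponents converge
to $(1,0,0)$ or to $(-\frac13,\frac23,\frac23)$, and the first case is
generic. In that case the Kretschmann scalar equals
$192m^2\re(\kappa^2)\log^2t+O(|\log t|)$ in the whole light cone of the
corner, where $m>0$ and $\kappa$ is an explicit function of the $3$-jet
of the Ernst potential at one regular point. Generic axis singularities
are therefore only logarithmic.
\end{abstract}

\maketitle

\section*{Introduction}
Generic cosmological vacuum spacetimes are expected to end in curvature
singularities, a statement which implies strong cosmic censorship in the
$C^2$ class. For Gowdy spacetimes the possible spatial topologies are
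$T^3$, $S^3$, $S^2\times S^1$ and the lens spaces. The polarized case was
treated by Chru\'sciel, Isenberg and Moncrief \cite{CIM}. Without
polarization, Ringstr\"om \cite{R1,R2} proved that an open and dense set
of data on $T^3$ has curvature blow-up along every causal curve
approaching the singularity.

On the other manifolds the symmetry has two rotation axes, and the
toroidal theory applies only away from them. St\aa hl \cite{St} observed
that the signed asymptotic velocity on an axis, if it exists, must be
$-1$ or $3$. Both values lie outside the range where Fuchsian methods
produce the full number of free functions, and he suggested that spikes
may generally form there. Garfinkle \cite{Ga} studied the problem
numerically. Recently Cacciatori and Ursino \cite{CU2} proved that the
$C^2$-inextendible data on $S^3$ contain a residual set with nonempty
interior. Their volume argument avoids the need for blow-up on the axes,
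and their open set lies near one explicit solution. Blow-up along all
causal curves, stability on a dense set, and the behavior of large
solutions at the axes were left open. We settle these three questions.

\subsection*{Main result: curvature blow-up along every causal curve}
Let $\D$ be the space of smooth $T^2$-invariant vacuum data on $S^3$,
$S^2\times S^1$ or a lens space, with the $C^\infty$ topology. Write
$\K=R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}$.
Theorem~\ref{thm:main} gives an open and dense set
$\mathcal G\subset\D$ for which
\[
 \boxed{\ \K\text{ is unbounded at both ends of every inextendible
 causal curve.}\ }
\]
In particular the maximal globally hyperbolic development (MGHD) of each
datum in $\mathcal G$ is $C^2$-inextendible.

\subsection*{The singularity on the axes}
Near a corner there are conformal coordinates $(t,r)$ in which the area
element of the orbits is $tr$. The axis is $r=0$ and the singularity is
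$t=0$. Theorem~\ref{thm:axis} shows, for every spacetime in
Chru\'sciel's standard class, that the squared length of a Killing field
tangent to the axis is asymptotic to $mt^2$ or to $mt^{-2}$, with $m>0$.
These are St\aa hl's two velocities. The first alternative is generic,
although its limiting Kasner metric is flat. The curvature comes from
the next term of the expansion (Theorem~\ref{thm:cone}):
\[
 \K=192\,m^2\re(\kappa^2)\log^2t+O(|\log t|)
 \qquad\text{uniformly for }0\le r\le t .
\]
The complex number $\kappa$ is given by the explicit formula
\eqref{eq:kappa}.

\subsection*{From the axes to the rest of the singularity}
Let $\nu_-(\theta)$ and $\nu_+(\theta)$, $0<\theta<\pi$, be the
asymptotic velocities at the past and future singularities. Curvature
blows up wherever the velocity differs from one. The obstacle to
openness is that the velocity approaches an odd integer at the axes.
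Theorem~\ref{thm:velocity} shows that the same number $\kappa$ governs
this approach, and also links the two singularities:
\[
 \Bigl|\cos\frac{\pi\nu_+(\pi-\theta)}2\Bigr|
 =\Bigl|\cos\frac{\pi\nu_-(\theta)}2\Bigr|
 =\frac\pi2|\kappa|\,\theta^2+O(\theta^3).
\]
For spacetimes with a regular past Cauchy horizon, relations between the
two ends were found by Hennig and Ansorg \cite{HA} and by Beyer and
Hennig \cite{BH}.

\subsection*{Method and organization}
We use the linear system of the Ernst equation, due to Belinskii and
Zakharov \cite{BZ} and Maison \cite{Ma}, in the form given in \cite{BM}.
Integrating it along axes and characteristics is an established
technique \cite{HE,HA,BH,FR}. The new point is that, at a corner, the
Einstein constraint turns it into a linear equation over a
\emph{resonant} saddle. The number $\kappa$ is the first resonant
coefficient of its Poincar\'e--Dulac normal form. One real slice of this
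normal form gives the solution on the axis, and another gives the
velocity near the axis.

Section~\ref{sec:setup} fixes notation and states the two theorems that
we import. Section~\ref{sec:linear} constructs the normal form.
Sections~\ref{sec:axis} and~\ref{sec:cone} treat the axis and its light
cone, and Section~\ref{sec:velocity} treats the remaining endpoints.
Section~\ref{sec:generic} proves openness and density.

\setcounter{tocdepth}{1}
\tableofcontents

\section{The Gowdy square and the Ernst reduction}\label{sec:setup}
Let $\Sigma$ be $S^3$, $S^2\times S^1$ or a lens space, with a fixed
effective $T^2$-action. The orbit space is a closed interval whose ends
are the axes. Let $R$ be the area element of the orbits. Denote by
$\D_0\subset\D$ the set of data for which each of the two null
derivatives of $R$ has exactly one zero on the orbit interval, and that
zero is simple.

\begin{theorem}[Chru\'sciel {\cite[Proposition~5.1, Theorems~6.1 and~6.3]{Ch}}]
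\label{thm:chrusciel}
The set $\D_0$ is open and dense in $\D$. Each datum in $\D_0$ is
induced on an invariant Cauchy surface of a smooth vacuum spacetime
$(0,\pi)\times\Sigma$ with metric
\begin{equation}\label{eq:metric}
 g=N^2(-ds^2+d\theta^2)+f(dx+Q\,dy)^2+\frac{R^2}{f}\,dy^2,
 \qquad R=R_0\sin s\sin\theta .
\end{equation}
Here $R_0>0$ is constant, and $N,f,Q$ depend on
$(s,\theta)\in(0,\pi)\times[0,\pi]$.
\end{theorem}

We take for $\partial_y$ the generator of period $2\pi$ that vanishes at
$\theta=0$. For $\partial_x$ we take a real multiple of a fixed generator
that vanishes on neither axis, scaled so that $R_0=1$. Smoothness at
$\theta=0$ means that $\log N$, $\log f$ and $Q$ are smooth and even in
$\theta$, and that
\begin{equation}\label{eq:regular}
 Q=0,\qquad N^2f=R_\theta^2\qquad\text{at }\theta=0 .
\end{equation}
We state local results at the corner $(s,\theta)=(0,0)$. The other three
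corners are obtained by reflecting $s$ or $\theta$ and adapting the
Killing basis.

The coefficients in \eqref{eq:metric} depend continuously on the datum,
in $C^\infty$ on compact sets. Indeed, in any conformal coordinates $R$
solves the flat wave equation with Dirichlet conditions. It is therefore
the difference of the values of one periodic function at the two null
coordinates. This function is read off from the datum, and on $\D_0$ it
is a Morse function with two critical points. The coordinates
$s\pm\theta$ reparametrize it to a cosine, which is a continuous
operation by the Morse lemma. Cauchy stability then gives the assertion;
see also \cite[proof of Lemma~5.1]{CU2}.

\medskip
\paragraph{The reduced equations.}
Put $U=s-\theta$, $V=s+\theta$ and $f=Re^P$. Let $u=u(U)$, $v=v(V)$ be
null coordinates, and write the metric of the orbit space as
$-N^2du\,dv$. Thus $N$ always refers to the coordinates in use. For
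$j\in\{u,v\}$ set
\[
 \rho_j=R_j/R,\qquad \sigma_j=P_j+ie^PQ_j .
\]
The Ernst potential is $\E=f+ib$, where
$db=R^{-1}f^2(Q_v\,dv-Q_u\,du)$. It is smooth and even at both axes.
In terms of
\[
 A=\E_u/f=\rho_u+\bar\sigma_u,\qquad B=\E_v/f=\rho_v+\sigma_v,
\]
the evolution equations and the constraints are
\begin{gather}
 A_v-iA\im B=B_u-iB\im A=-\tfrac12(\rho_vA+\rho_uB),\label{eq:ernst}\\
 R_u\,\partial_u\log(N^2f)=R_{uu}+\tfrac12R|A|^2,\qquad
 R_v\,\partial_v\log(N^2f)=R_{vv}+\tfrac12R|B|^2.\label{eq:constraint}
\end{gather}
Equation \eqref{eq:ernst} is the wave map equation, with weight $R$, for
the map $X=b+if$ into the hyperbolic upper half-plane. The M\"obius
action of $SL_2(\mathbb R)$ on $X$ preserves this equation, as well as
$|A|$ and $|B|$.

Until Section~\ref{sec:generic} we use
\[
 u=2\sin\frac U2,\qquad v=2\sin\frac V2,\qquad
 t=\frac{v+u}2,\qquad r=\frac{v-u}2,\qquad R=\frac{v^2-u^2}4=tr .
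\]
These are coordinates on $V<\pi$. The axis is $u=v$, and $N^2f=t^2$
there. On $u=0$ we have $R_u=0$, so the first constraint becomes
\begin{equation}\label{eq:matching}
 |A(0,v)|=2/v .
\end{equation}

\medskip
\paragraph{Endpoints away from the axes.}
Put $Z=(u^2+v^2)/4=1-\cos s\cos\theta$. In the triangle
$s<\theta<\pi-s$ the functions $(R,Z)$ are conformal coordinates, and
$g$ has the $T^3$-Gowdy form with areal time $R$.

\begin{theorem}[Ringstr\"om {\cite[Proposition~1]{R2}, \cite[Proposition~1.19]{R1}}]
\label{thm:ringstrom}
Let $0<\theta_0<\pi$ and $Z_0=1-\cos\theta_0$. There is
$\nu_-(\theta_0)\ge0$ such that, uniformly on $|Z-Z_0|\le R$ as $R\to0$,
\[
 |RP_R|\to\nu_-(\theta_0),\qquad RP_Z,\ Re^PQ_R,\ Re^PQ_Z\to0 .
\]
If $\nu_-(\theta_0)\ne1$, then $\K$ is unbounded along every causal curve
ending at $(s,\theta)=(0,\theta_0)$.
\end{theorem}

The cited statements concern periodic solutions. They apply here by
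finite propagation speed: data on a short interval extend to even
periodic data, which satisfy the periodic momentum constraint. The
velocity $\nu_+$ at $s=\pi$ is defined in the same way. Neither velocity
depends on the Killing basis, since a change of basis acts on $(P,Q)$ by
an isometry of $dP^2+e^{2P}dQ^2$.

\section{The linear system and its resonant normal form}\label{sec:linear}
Let $E_{12},E_{21}$ be the off-diagonal matrix units, and put
\[
 H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad J=E_{12}-E_{21},\quad
 S(z)=\frac12\begin{pmatrix}\re z&\im z\\ \im z&-\re z\end{pmatrix},\quad
 F=\frac1{\sqrt f}\begin{pmatrix}f&b\\0&1\end{pmatrix}.
\]
Then $[J,S(z)]=S(-2iz)$ and $F\cdot i=X$. For $0<w<4$ define
\begin{equation}\label{eq:lax}
 \Omega_w=\frac{db}{2f}\,J+\lambda\,S(A)\,du+\lambda^{-1}S(B)\,dv,
 \qquad \lambda^2=\frac{v^2-w}{u^2-w}.
\end{equation}
We choose $\lambda>0$ where $\lambda^2>0$, and $\lambda=i|\lambda|$ where
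$\lambda^2<0$. The forms $A\,du$ and $B\,dv$ do not depend on the choice
of null coordinates, so \eqref{eq:lax} also makes sense for $V\ge\pi$.
Setting $\lambda=1$ gives $F^{-1}dF$. The \emph{transport} along a path
is the final value of the solution of $d\Phi=\Phi\,\Omega_w$ with initial
value $\one$.

\begin{lemma}[Flatness and boundary values]\label{lem:flat}
In each component of $\{u^2\ne w,\ v^2\ne w\}$ the transport is
invariant under homotopies with fixed ends. The paths may meet or follow
the bounding characteristics, and may pass through a point where two of
them meet on an axis. Transport along these characteristics lies in
$SO(2)$.
\end{lemma}
\begin{proof}
The $J$-component of $d\Omega_w+\Omega_w\wedge\Omega_w$ does not depend
on $\lambda$, so it vanishes as it does for $F^{-1}dF$. By
\eqref{eq:ernst}, the coefficient of the symmetric component is
\[
 (\lambda^{-1})_uS(B)-\lambda_vS(A)
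 +(\lambda^{-1}-\lambda)\frac{uS(B)-vS(A)}{v^2-u^2}.
\]
This vanishes because
\[
 \lambda_v=\frac{v(\lambda-\lambda^{-1})}{v^2-u^2},\qquad
 (\lambda^{-1})_u=\frac{u(\lambda-\lambda^{-1})}{v^2-u^2}.
\]
Near a side $u^2=w$, use $|u^2-w|^{1/2}$ as a coordinate. Then
$\Omega_w$ extends smoothly to the side, and restricts there to
$(db/2f)J$. The same holds at $v^2=w$. A vertex on an axis can be cut off
by a segment of length $O(\delta)$ on which $|\lambda|^{\pm1}$ has
bounded mean. Since $A$ and $B$ are bounded there, the transport along
this segment is $\one+O(\delta)$. Let $\delta\to0$.
\end{proof}

\paragraph{The equation on one characteristic.}
On $v=1$, for $-1<u\le1$, put
\[
 a(u)=\frac{A(u,1)}{A(0,1)}\exp\Bigl(-i\int_0^u\im A(u',1)\,du'\Bigr)
 =1+a_1u+a_2u^2+O(u^3).
\]
The \emph{charge} of the corner is
\begin{equation}\label{eq:kappa}
 \boxed{\ \kappa=\re a_2-1+\tfrac23(\im a_1)^2
 +\tfrac i2\im(a_2-a_1^2).\ }
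\end{equation}
It depends continuously on the datum. Let $k(u)\in SO(2)$ solve
$k'=\frac12(\im A)\,kJ$. By \eqref{eq:matching} we can choose $k(0)$ so
that $kS(A)k^{-1}=2S(a)$. Writing $\Phi=\Psi k$, the transport equation
on $v=1$ becomes $\Psi_u=2\lambda\Psi S(a)$.

Introduce $z_\pm=u\pm\sqrt{u^2-w}$, so that $z_+z_-=w$. At fixed $w$ we
have $\sqrt{u^2-w}\,\partial_u=L$, where
$L=z_+\partial_{z_+}-z_-\partial_{z_-}$. Hence
\begin{equation}\label{eq:saddle}
 L\Psi=\Psi\mathcal A,\qquad
 \mathcal A=2\sqrt{1-z_+z_-}\;S\Bigl(a\Bigl(\frac{z_++z_-}2\Bigr)\Bigr),
 \qquad \mathcal A(0,0)=H .
\end{equation}
We use this equation on the two real planes $\{z_\pm\in\mathbb R\}$ and
$\{z_-=\bar z_+\}$. Near the origin $\mathcal A$ is smooth on both, with
the same Taylor series.

\begin{lemma}[Normal form]\label{lem:normal}
There is an entire function $G(z_+,z_-)$, with real Taylor coefficients,
$\det G=1$ and $G(0,0)=\one$, such that $\Psi=\widetilde\Psi G$ turns
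\eqref{eq:saddle} into
\begin{equation}\label{eq:normal}
 L\widetilde\Psi=\widetilde\Psi\left[H+
 \begin{pmatrix}\alpha(w)\,w&\beta(w)\,z_-^2\\
 \gamma(w)\,z_+^2&-\alpha(w)\,w\end{pmatrix}+\mathcal R\right].
\end{equation}
Here $\alpha,\beta,\gamma$ are real polynomials, and $\mathcal R$ is
smooth and $O(|z_+|^{20}+|z_-|^{20})$ on both planes. Moreover
\begin{equation}\label{eq:coeff}
 \alpha(0)=\tfrac12\re\kappa,\qquad
 \beta(0)=\gamma(0)=\tfrac12\im\kappa,\qquad
 G(t,t)\cdot i=i+O(t^2).
\end{equation}
All these objects depend continuously on the datum.
\end{lemma}
\begin{proof}
The new coefficient is $(G\mathcal A-LG)G^{-1}$. For trace-free $M$, the
choice $G=\exp(z_+^jz_-^lM)$ leaves the terms of degree less than $j+l$
unchanged and adds
\[
 z_+^jz_-^l\bigl([M,H]-(j-l)M\bigr)
\]
in degree $j+l$. The map $M\mapsto[M,H]$ has eigenvalues $0,-2,2$ on
$H,E_{12},E_{21}$. Thus every monomial can be removed except $w^jH$,
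$w^jz_-^2E_{12}$ and $w^jz_+^2E_{21}$. Proceeding degree by degree up to
degree $19$ gives \eqref{eq:normal}. The exponents used are polynomials
in the Taylor coefficients of $\mathcal A$, which gives continuity.

Write $a_1=2(\xi+i\eta)$. The terms of degrees one and two in
$\mathcal A$ are
\[
 \mathcal A_1=(z_++z_-)S(a_1),\qquad
 \mathcal A_2=\tfrac12(z_++z_-)^2S(a_2)-\tfrac12z_+z_-H .
\]
The first step uses $\exp(z_+G_++z_-G_-)$, where
\[
 G_+=\xi H+\tfrac13\eta E_{12}-\eta E_{21},\qquad
 G_-=-\xi H+\eta E_{12}-\tfrac13\eta E_{21}.
\]
Since $G_++G_-=\frac43\eta J$ generates rotations about $i$, the last
assertion in \eqref{eq:coeff} follows. After this step the quadratic
term is $\mathcal A_2+\frac12[z_+G_++z_-G_-,\mathcal A_1]$. Its
coefficient of $z_+z_-H$ is $\frac12(\re a_2-1)+\frac43\eta^2$. Its
coefficients of $z_-^2E_{12}$ and $z_+^2E_{21}$ both equal
$\frac14\im a_2-2\xi\eta$. Later steps do not change these three numbers,
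and comparison with \eqref{eq:kappa} finishes the proof.
\end{proof}

\section{Large-data asymptotics on the axis}\label{sec:axis}
We write $O_n(h)$ for a function of $t$ which is $O(h)$ after applying
$(t\partial_t)^j$, for each $0\le j\le n$.

\begin{theorem}[Axis dichotomy]\label{thm:axis}
For every datum in $\D_0$, exactly one of the following holds on the axis
as $t\to0$, with constants $m>0$ and $b_0,c\in\mathbb R$:
\begin{align}
 \E&=ib_0+mt^2\bigl(1+ic+\kappa\,t^2\log t+O_2(t^2)\bigr),
 \tag{F}\label{eq:F}\\
 f&=mt^{-2}\bigl(1+O_2(t^2|\log t|)\bigr).\tag{S}\label{eq:S}
\end{align}
The Kasner exponents on the axis tend to $(1,0,0)$ in case \eqref{eq:F}
and to $(-\frac13,\frac23,\frac23)$ in case \eqref{eq:S}. The data of
type \eqref{eq:F} form an open set.
\end{theorem}

\begin{proof}
\emph{Reduction to the characteristic.}
Take $w=t^2$ small, and apply Lemma~\ref{lem:flat} to the triangle
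$\sqrt w\le u\le v\le1$. On the axis $\lambda=1$ and
$\Omega_w=F^{-1}dF$. Along $u=\sqrt w$ the transport fixes $i$.
Consequently, if $\Psi$ solves \eqref{eq:saddle} with
$\Psi=F(1,1)k(1)^{-1}$ at $u=1$, then
\begin{equation}\label{eq:axisformula}
 X|_{u=v=t}=\Psi|_{z_+=z_-=t}\cdot i .
\end{equation}

\emph{Passage near the saddle.}
At fixed $w$ put $z=z_+$, so that $z_-=w/z$ and $L=z\partial_z$. The
variable $z$ decreases from $1+\sqrt{1-w}$ to $t$. Write
\[
 \Psi=W\,z^{D(w)}z^HG,\qquad
 D(w)=\begin{pmatrix}\alpha w&\beta w^2\\ \gamma&-\alpha w\end{pmatrix}.
\]
By \eqref{eq:normal},
\[
 \partial_zW=W\mathcal R_1,\qquad
 \mathcal R_1=z^{-1}z^Dz^H\,\mathcal R(z,w/z)\,z^{-H}z^{-D},
\]
and the initial value of $W$ is smooth in $w$ up to $w=0$. Multiply
$\mathcal R_1$ by $\chi(w/z^2)$, where $\chi$ is smooth, equals one on
$[0,1]$ and vanishes on $[2,\infty)$. This changes nothing for $z\ge t$.

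On the support of the cutoff we have $w/z\le2z$. Also
$D^2=(\alpha^2+\beta\gamma)w^2\one$, so $z^{\pm D}$ and its
$w$-derivatives are bounded there by powers of $1+|\log z|$. Hence
$\chi\mathcal R_1=O(z^{16})$, and its derivatives of order $j\le4$ in
$(z,w)$ are $O(z^{16-2j})$. It therefore extends by zero to a $C^4$
function up to $z=0$, for small $w\ge0$. So $W$ is $C^4$ up to $z=0$, and
$W(t,t^2)=W(0,t^2)+O(t^{17})$. Taylor's formula for the $C^4$ function
$t\mapsto W(t,t^2)$ gives
\[
 W(t,t^2)=M_0\bigl(\one+t^2M_1+O_2(t^4)\bigr),\qquad
 M_0=W(0,0)\in SL_2(\mathbb R).
\]

\emph{The two cases.}
Put $c=(M_1)_{12}$. By \eqref{eq:coeff},
\[
 t^{-H}\bigl(\one+t^2M_1+O_2(t^4)\bigr)t^H=\one+cE_{12}+O_2(t^2),\qquad
 t^{-H}D(t^2)\,t^H=t^2S(\kappa)+O_2(t^4).
\]
At $z=t$ we thus have
\[
 \Psi=M_0\,t^H\bigl(\one+cE_{12}+O_2(t^2)\bigr)
 \bigl(\one+t^2\log t\,S(\kappa)+O_2(t^2)\bigr)G(t,t).
\]
The infinitesimal action of $S(\kappa)$ at $i$ is $i\bar\kappa$. Hence
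\eqref{eq:coeff} and \eqref{eq:axisformula} give
\[
 X=M_0\cdot\zeta,\qquad
 \zeta=t^2\bigl(c+i+i\bar\kappa\,t^2\log t+O_2(t^2)\bigr).
\]
If $(M_0)_{22}\ne0$, then $M_0\cdot\zeta=b_0+m\zeta+O(\zeta^2)$ is
holomorphic near zero, with $m=(M_0)_{22}^{-2}$. Since $\E=i\bar X$,
this gives \eqref{eq:F}. If $(M_0)_{22}=0$, then
$M_0\cdot\zeta=b_0-m'/\zeta$ with $m'>0$, and taking imaginary parts
gives \eqref{eq:S}.

The matrix $M_0$ is obtained by solving the equation for $W$ at $w=0$.
After fixing the additive constant in $b$, and locally the sign of
$k(0)$, it depends continuously on the datum. This proves openness.

Finally, the principal curvatures of a $t$-slice on the axis are
proportional to $\partial_t\log\sqrt f$, $\partial_t\log N$ and
$\partial_t\log N$. Since $N=t/\sqrt f$ there, their ratios tend to
$1:0:0$ or to $-1:2:2$.
\end{proof}

\section{Logarithmic curvature blow-up in the light cone of a corner}
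\label{sec:cone}
Every causal curve ending at the corner eventually lies in
\[
 \mathcal C=\{0\le u\le v,\ 0<v\le\tfrac12\}.
\]
In this region $0\le r\le t$ and $t\le v\le2t$.

\begin{theorem}[Curvature near a corner]\label{thm:cone}
In case \eqref{eq:F}, uniformly in $\mathcal C$ as $t\to0$,
\[
 \boxed{\ \K=192\,m^2\re(\kappa^2)\log^2t+O(|\log t|).\ }
\]
\end{theorem}

We first remove the constant $c$. Replacing $\partial_x$ by
$\partial_x+\omega\partial_y$ leaves $R$ unchanged, leaves $f$ unchanged
on the axis, and replaces $Q$ by $Q+\omega R^2/f^2+O(r^4)$. Since
$b_t=f^2Q_r/R$, it adds $\omega t^2$ to $b$ on the axis, up to a
constant. We take $\omega=-mc$. In this section we may therefore assume
\eqref{eq:F} with $c=0$, and with the same $m$ and
$\kappa=\kappa_1+i\kappa_2$.

Put $p=tA-1$ and $q=tB-1$. These functions are smooth on $\mathcal C$,
and \eqref{eq:ernst} becomes
\begin{equation}\label{eq:pq}
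 p_v=\frac{u(q-p)}{v^2-u^2}+\frac it(1+p)\im q,\qquad
 q_u=\frac{v(q-p)}{v^2-u^2}+\frac it(1+q)\im p .
\end{equation}
On the axis, \eqref{eq:F} gives
\begin{equation}\label{eq:pqaxis}
 p=q=(\kappa_1+2i\kappa_2)\,t^2\log t+O_1(t^2).
\end{equation}
We propagate this information sideways from the axis. The first half of
the next proof is a radial version of the characteristic maximum
principle, which is used in the time direction in \cite[Section~4]{CU1}.

\begin{lemma}[Sideways estimate]\label{lem:side}
Let $\mu>0$ and $C\ge1$. Suppose that smooth complex functions $y_1,y_2$
on $\mathcal C$ satisfy, for $0<u<v$,
\[
 \partial_vy_1=\frac{u(y_2-y_1)}{v^2-u^2}+i\beta_1y_1+h_1,\qquad
 \partial_uy_2=\frac{v(y_2-y_1)}{v^2-u^2}+i\beta_2y_2+h_2,
\]
where $\beta_1,\beta_2$ are real functions and
\[
 |h_1|\le C(|y_2|+v^\mu)/v,\qquad |h_2|\le C(|y_1|+v^\mu)/v .
\]
If $|y_1|,|y_2|\le Cv^\mu$ on the axis, then $|y_1|+|y_2|=O(v^\mu)$ on
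$\mathcal C$.
\end{lemma}
\begin{proof}
Wherever the differentiated modulus is nonzero,
\begin{equation}\label{eq:moduli}
 \partial_v|y_1|\le\frac{u(|y_2|-|y_1|)}{v^2-u^2}+|h_1|,\qquad
 -\partial_u|y_2|\le\frac{v(|y_1|-|y_2|)}{v^2-u^2}+|h_2| .
\end{equation}
Fix $n>2C$ and $u_1>0$, and put $\Lambda=v^\mu(v/u)^n$. Suppose that the
maximum of $\max(|y_1|,|y_2|)/\Lambda$ on
$\mathcal C\cap\{u\ge u_1\}$ exceeds $C$. It is then attained off the
axis. If $y_1$ attains it, comparison with smaller values of $v$ gives
$\partial_v|y_1|\ge n|y_1|/v$. But \eqref{eq:moduli} gives
$\partial_v|y_1|\le2C|y_1|/v$, a contradiction. If $y_2$ attains it,
comparison with larger values of $u$ gives
$-\partial_u|y_2|\ge n|y_2|/u\ge n|y_2|/v$, again a contradiction. Thus
$|y_1|,|y_2|\le C\Lambda$. This proves the lemma on $u\ge\delta v$, for
each $\delta\in(0,\frac12]$, with a constant $C_\delta$.

Let $Y_j$ be the maximum of $|y_j|/v^\mu$ on
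$\mathcal C\cap\{u_1\le u\le\delta v\}$. There both coefficients in
\eqref{eq:moduli} are at most $2/v$. Drop the negative terms. Integrate
the first inequality in increasing $v$, and the second in decreasing $u$,
starting from the line $u=\delta v$. With $C'=C+2$ we obtain
\[
 Y_1\le C_\delta+\frac{C'}\mu(Y_2+1),\qquad
 Y_2\le C_\delta+C'\delta\,(Y_1+1).
\]
If $\delta<\mu/(2C'^2)$, these inequalities bound $Y_1,Y_2$ independently
of $u_1$. The bound extends to $u=0$ by continuity.
\end{proof}

\begin{lemma}[Expansion in the cone]\label{lem:expansion}
Let $p^0=\kappa_1tu+2i\kappa_2t^2$ and $q^0=\kappa_1tv+2i\kappa_2t^2$.
On $\mathcal C$ the functions $\hat p=p-p^0\log t$ and
$\hat q=q-q^0\log t$ are $O(t^2)$, their first derivatives are $O(t)$,
and $\hat p-\hat q=O(tr)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:side} to \eqref{eq:pq}, with $\beta_1=t^{-1}\im q$,
$\beta_2=t^{-1}\im p$ and $\mu=3/2$. This gives $p,q=O(t^{3/2})$.

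The pair $(p^0,q^0)$ solves the linearization of \eqref{eq:pq} at zero.
Therefore
\begin{equation}\label{eq:hat}
\begin{aligned}
 \hat p_v&=\Bigl(\frac1{4r}-\frac1{4t}\Bigr)(\hat q-\hat p)
 +\frac it\im\hat q+\frac it\,p\im q-\frac{p^0}{2t},\\
 \hat q_u&=\Bigl(\frac1{4r}+\frac1{4t}\Bigr)(\hat q-\hat p)
 +\frac it\im\hat p+\frac it\,q\im p-\frac{q^0}{2t}.
\end{aligned}
\end{equation}
The coefficients of $\hat q-\hat p$ are those of \eqref{eq:pq}, and the
last two terms in each line are $O(t)$. By \eqref{eq:pqaxis} and
Lemma~\ref{lem:side} with $\mu=2$, we get $\hat p,\hat q=O(t^2)$.

Differentiate \eqref{eq:hat} in $t$ at fixed $r$. The singular
coefficient $1/(4r)$ is unaffected, and the first equation becomes
\[
 \partial_v\hat p_t=\frac{u(\hat q_t-\hat p_t)}{v^2-u^2}
 +\frac{i\im q}t\,\hat p_t+\frac it(1+p)\im\hat q_t+O(1).
\]
The second is analogous. Lemma~\ref{lem:side} with $\mu=1$ gives
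$\hat p_t,\hat q_t=O(t)$.

Now add the two equations \eqref{eq:hat}, using
$2\partial_v=\partial_t+\partial_r$ and
$2\partial_u=\partial_t-\partial_r$. The result is
$\partial_r\bigl(r(\hat p-\hat q)\bigr)=O(tr)$. Integration from the axis
gives $\hat p-\hat q=O(tr)$. Then \eqref{eq:hat} gives
$\hat p_v,\hat q_u=O(t)$. Together with the $t$-derivatives, this
controls all first derivatives.
\end{proof}

The following curvature formula is standard; compare \cite{Gr}.

\begin{lemma}[Kretschmann scalar]\label{lem:K}
Off the axes, $\K=16N^{-4}\re(3\psi_2^2+\psi_0\psi_4)$, where
\begin{align*}
 \psi_2&=\tfrac12(\bar\sigma_u\sigma_v-\rho_u\rho_v),\\
 \psi_0&=\partial_v\sigma_v+
 \bigl(i\im\sigma_v+\partial_v\log(R/N^2)\bigr)\sigma_v,\\
 \bar\psi_4&=\partial_u\sigma_u+
 \bigl(i\im\sigma_u+\partial_u\log(R/N^2)\bigr)\sigma_u .
\end{align*}
\end{lemma}
\begin{proof}
Use an orthonormal frame with $e_2,e_3$ tangent to the orbits and $e_2$
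parallel to $\partial_x$. Curvature components with an odd number of
orbit indices vanish, because $(x,y)\mapsto(-x,-y)$ is a local isometry.
The orbits are flat, and their null second fundamental forms are
$\frac12\rho_j\one+S(\sigma_j)$.

The Gauss and Ricci equations give $R_{2323}=\pm2N^{-2}\re\psi_2$ and
$R_{0123}=\pm2N^{-2}\im\psi_2$. In vacuum the components of boost weight
zero contribute $12(R_{2323}^2-R_{0123}^2)=48N^{-4}\re(\psi_2^2)$ to
$\K$. For orbit indices $a,b$, the Riccati equations give
$(R_{avbv})=-S(\psi_0)$ and $(R_{aubu})=-S(\bar\psi_4)$. These components
contribute
\[
 8(g^{uv})^2\tr\bigl(S(\psi_0)S(\bar\psi_4)\bigr)
 =16N^{-4}\re(\psi_0\psi_4).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Put $e(z)=\re z+\frac12|z|^2$. The constraints \eqref{eq:constraint} read
\begin{equation}\label{eq:N}
 \partial_v\log N^2=\frac{2r\,e(q)}{tv}-\frac{\re q}t,\qquad
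 \partial_u\log N^2=-\frac{2r\,e(p)}{tu}-\frac{\re p}t .
\end{equation}
By \eqref{eq:matching}, $e(p)=0$ on $u=0$. The function
$e(p)-\kappa_1tu\log t=\re\hat p+\frac12|p|^2$ thus vanishes on $u=0$,
and its $u$-derivative is $O(t)$. Hence
\begin{equation}\label{eq:ep}
 e(p)/u=\kappa_1t\log t+O(t).
\end{equation}
Both derivatives in \eqref{eq:N} are therefore $O(t|\log t|)$. Since
$N^2=t^2/f$ on the axis, we get $N^{-2}=m+O(t^2|\log t|)$ on
$\mathcal C$.

We have $\rho_v=v/(2tr)$, $\rho_u=-u/(2tr)$, $\sigma_v=\rho_u+q/t$ and
$\bar\sigma_u=\rho_v+p/t$. Substituting these and \eqref{eq:N} in
Lemma~\ref{lem:K} gives the exact identities
\begin{align*}
 \psi_2&=\frac{p+q+2pq}{4t^2}+\frac{q-p}{4tr},\\
 \psi_0&=\frac{q_v}t+\frac{q+2q^2}{2t^2}+\frac{e(q)}{v}\,\frac{u-2rq}{t^2},\\
 \psi_4&=\frac{p_u}t+\frac{p+2p^2}{2t^2}+\frac{e(p)}{u}\,\frac{v+2rp}{t^2}.
\end{align*}
Lemma~\ref{lem:expansion} and \eqref{eq:ep} now yield
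\[
 \psi_2=\kappa\log t+O(1),\qquad
 \psi_0=3\kappa\log t+O(1),\qquad \psi_4=3\kappa\log t+O(1).
\]
Thus $3\psi_2^2+\psi_0\psi_4=12\kappa^2\log^2t+O(|\log t|)$. This proves
the estimate for $0<u<v$, and by continuity of $\K$ on all of
$\mathcal C$.
\end{proof}

\begin{remark}[Strength of the singularity]
In case \eqref{eq:F}, proper time along an axis geodesic orthogonal to
the orbits is asymptotic to $t/\sqrt m$. The proof shows that the
curvature components in a parallel frame are $O(|\log t|)$. They are
therefore integrable along this geodesic, even when $\K$ diverges.
\end{remark}

\section{The asymptotic velocity between the axes}\label{sec:velocity}
For $0<\theta<\pi$ put $\Gamma(\theta)=|\cos(\pi\nu_-(\theta)/2)|$.

\begin{theorem}[Control of the velocity]\label{thm:velocity}
For data in $\D_0$ the following hold.
\begin{enumerate}
\item $\Gamma(\theta)$ is jointly continuous in the datum and in
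$\theta\in(0,\pi)$.
\item $|\cos(\pi\nu_+(\pi-\theta)/2)|=\Gamma(\theta)$.
\item $\Gamma(\theta)=\frac\pi2|\kappa|\theta^2+O(\theta^3)$ as
$\theta\to0$, locally uniformly in the datum.
\end{enumerate}
\end{theorem}

We return to the Killing basis of Section~\ref{sec:setup}. Fix
$\theta_0\in(0,\pi)$ and let $w=4\sin^2(\theta_0/2)$. In the rectangle
\[
 \Pi=\{|U|<\theta_0,\ \theta_0<V<2\pi-\theta_0\}
\]
we have $\lambda^2<0$, so $\Omega_w$ takes values in $\mathfrak{su}(2)$.
Two vertices of $\Pi$ are the singular points $(s,\theta)=(0,\theta_0)$
and $(\pi,\pi-\theta_0)$. The rest of its boundary consists of two broken
light rays, $\ell_0$ and $\ell_\pi$, reflected at the axes $\theta=0$ and
$\theta=\pi$ respectively.

For $\mathcal U\in SU(2)$, the entrywise imaginary part $\im\mathcal U$
lies in the real two-dimensional space $S(\mathbb C)$. We measure it in
the operator norm.

\begin{lemma}[Velocity as a holonomy]\label{lem:holonomy}
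The transport $\mathcal U$ along any path in $\Pi$ from $\ell_\pi$ to
$\ell_0$ satisfies $\|\im\mathcal U\|=\Gamma(\theta_0)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:flat}, a change of path multiplies $\mathcal U$ on the
left and right by elements of $SO(2)$. So $\|\im\mathcal U\|$ does not
depend on the path. Near the past vertex, use the segment on which $R$
is constant and $Z=Z_0+R\cos\phi$, $0\le\phi\le\pi$. There
$\lambda=i\cot(\phi/2)$, and
\[
 \Omega_w=\left[iS\Bigl(\frac{R\E_R}f-\cos\phi\,\frac{R\E_Z}f\Bigr)
 -\frac{\sin\phi}2\,\im\Bigl(\frac{R\E_Z}f\Bigr)J\right]d\phi .
\]
By the definition of $b$,
\[
 R\E_R/f=1+RP_R+iRe^PQ_Z,\qquad R\E_Z/f=RP_Z+iRe^PQ_R .
\]
By Theorem~\ref{thm:ringstrom} these functions converge uniformly to
$1\pm\nu_-(\theta_0)$ and to $0$ as $R\to0$. The sign is fixed because
the cone $|Z-Z_0|\le R$ is connected. Hence $\mathcal U$ tends to
$\exp\bigl(\frac{i\pi}2(1\pm\nu_-(\theta_0))H\bigr)$, whose imaginary
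part is $\cos(\pi\nu_-(\theta_0)/2)\,H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:velocity}]
Let $\theta_0$ range over a compact subinterval of $(0,\pi)$, fix a small
$s_0>0$, and use the path
\begin{equation}\label{eq:path}
 s=s_0,\qquad\theta=\theta_0+s_0\cos\phi,\qquad0\le\phi\le\pi .
\end{equation}
Along it $|\lambda|$ equals $\cot(\phi/2)$ times a smooth positive
function. The pull-back of $\Omega_w$ is therefore smooth in
$(\phi,\theta_0)$, and it depends continuously on the datum. This proves
(1).

Near the future vertex, $(R,Z)$ are again areal coordinates. The
computation in Lemma~\ref{lem:holonomy} applies there with
$\nu_+(\pi-\theta_0)$ in place of $\nu_-(\theta_0)$, to a path from
$\ell_0$ to $\ell_\pi$. Since $\im(\mathcal U^{-1})=-\im\mathcal U$ on
$SU(2)$, we obtain (2).

For (3), put $\varepsilon=\sqrt w$ and use the path $v=1$,
$-\varepsilon\le u\le\varepsilon$. On it $z_\pm=\varepsilon e^{\pm i\phi}$
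with $-\pi\le\phi\le0$, and $L=-i\partial_\phi$. Write
$\Psi=Ye^{i\phi H}G$. Lemma~\ref{lem:normal} gives
\[
 \partial_\phi Y=iY\bigl(\varepsilon^2S(\kappa)+O(\varepsilon^4)\bigr).
\]
Up to the rotations $k(\pm\varepsilon)$, the transport is therefore
\[
 -G(-\varepsilon,-\varepsilon)^{-1}
 \bigl(\one+i\pi\varepsilon^2S(\kappa)+O(\varepsilon^4)\bigr)
 G(\varepsilon,\varepsilon).
\]
The outer factors are real and equal to $\one+O(\varepsilon)$. Also
$\|S(\kappa)\|=|\kappa|/2$ and $\varepsilon=\theta_0+O(\theta_0^3)$. This
proves the expansion. The constants are locally uniform by the
continuity statement in Lemma~\ref{lem:normal}.
\end{proof}

\section{Openness, density and inextendibility}\label{sec:generic}
Let $\mathcal G\subset\D_0$ consist of the data such that
\begin{enumerate}
\item[(G1)] all four corners are of type \eqref{eq:F};
\item[(G2)] all four charges satisfy $\re(\kappa^2)\ne0$;
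\item[(G3)] $\Gamma(\theta)\ne0$ for every $\theta\in(0,\pi)$.
\end{enumerate}

\begin{theorem}[Generic curvature blow-up]\label{thm:main}
The set $\mathcal G$ is open and dense in $\D$. For each datum in
$\mathcal G$, the spacetime \eqref{eq:metric} is the MGHD. Its
Kretschmann scalar is unbounded at both ends of every inextendible causal
curve, and it is $C^2$-inextendible.
\end{theorem}

Density requires perturbations that respect the constraints. There is
one global constraint, which we restore by variations of both signs. A
related compensation is used in \cite[Lemma~4.1]{CU2}. In this section
$A$, $B$ and $N$ refer to the null coordinates $(U,V)$.

\begin{lemma}[Completion of a local perturbation]\label{lem:complete}
Let $g$ be a vacuum metric of the form \eqref{eq:metric}. Let
$0<s_0<\pi/2$, and let $I\subset[0,\pi-s_0)$ be a compact interval.
Consider Ernst data on $s=s_0$ that converge to the data $(\E,\E_s)$ of
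$g$ in $C^\infty$ on a neighborhood of $I$. Assume that they are even if
$0\in I$, and that $|A|$ is unchanged at $\theta=s_0$ if $s_0\in I$.
Then all but finitely many of them are the Ernst data on $I$ of vacuum
metrics \eqref{eq:metric} on $(0,\pi)\times\Sigma$ which converge to $g$
in $C^\infty$ on compact sets.
\end{lemma}
\begin{proof}
The relations $Q_\theta=Rb_s/f^2$ and $Q_s=Rb_\theta/f^2$ convert Ernst
data into data $(P,Q,P_s,Q_s)$ near $I$. We keep the old value of $Q$ at
the left end of $I$. If $0\in I$, the new $Q$ and $Q_s$ are even and
vanish on the axis. Join these data to the old ones with a fixed cutoff
equal to one near $I$. Choose its support so that it contains none of
the points $0,s_0,\pi-s_0$ lying outside $I$. We do not change $R$.

The constraints \eqref{eq:constraint} prescribe both first derivatives of
$\log(N^2f)$ along the slice. Their right sides still vanish at the
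simple zeros $\theta=s_0$ of $R_U$ and $\theta=\pi-s_0$ of $R_V$. So
these derivatives are smooth and converge to the old ones. At
$\theta=0$ they have the required parity and satisfy
$\partial_s\log(N^2f)=\partial_s\log R_\theta^2$. Fix the constant of
integration by \eqref{eq:regular}. We obtain smooth vacuum data on
$\Sigma$ provided that $N$ has its old value near $\theta=\pi$. This is
the single condition
\[
 \Delta:=\frac12\int_0^\pi\left(\frac{|B|^2-|B_*|^2}{\rho_V}
 -\frac{|A|^2-|A_*|^2}{\rho_U}\right)d\theta=0,
\]
where the star marks the quantities of $g$.

Choose a real function $\varphi$ with compact support in
$(s_0,\pi-s_0)$, disjoint from the support of the cutoff. On this
interval $\rho_U,\rho_V>0$. Add $(\epsilon_1+\epsilon_2)\varphi$ to $P$
and $(\epsilon_1-\epsilon_2)\varphi'$ to $P_s$. For the data of $g$ we
have, at $\epsilon=0$,
\[
 \Delta=0,\qquad
 \partial_{\epsilon_1}^2\Delta=\int\frac{\varphi'^2}{\rho_V}
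 +O\Bigl(\int\varphi^2\Bigr),\qquad
 \partial_{\epsilon_2}^2\Delta=-\int\frac{\varphi'^2}{\rho_U}
 +O\Bigl(\int\varphi^2\Bigr).
\]
Fix $\varphi$ so oscillatory that these second derivatives have opposite
signs. Then $\Delta$ takes both signs on every disc about $\epsilon=0$.
On any fixed disc the same is true for all sufficiently late members of
the sequence. The intermediate value theorem gives zeros of $\Delta$
with $\epsilon\to0$.

The resulting vacuum data converge to those of $g$. They have the same
$R$ and $R_s$, so they lie in $\D_0$ and have the same coordinates
$(s,\theta)$. Theorem~\ref{thm:chrusciel} and continuous dependence give
the required metrics.
\end{proof}

These metrics induce convergent data on the original Cauchy surface. To
prove density we may therefore perturb on any convenient slice $s=s_0$.

\begin{lemma}[The corner conditions]\label{lem:corner}
Conditions \textup{(G1)} and \textup{(G2)} define an open and dense
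subset $\D_1$ of $\D_0$.
\end{lemma}
\begin{proof}
Both conditions are open at each corner, by Theorem~\ref{thm:axis} and
\eqref{eq:kappa}. It suffices to prove that each one is dense at the
corner $(0,0)$.

A corner is of type \eqref{eq:S} exactly when $X\to\infty$ along the
axis. In that case take $I=[0,\theta_1]$ with $s_0<\theta_1<\pi-s_0$.
Near $I$ replace the data of $X$ by those of $M\cdot X$, where
$M\in SO(2)\setminus\{\one\}$ tends to $\one$. This preserves evenness
and $|A|$, so Lemma~\ref{lem:complete} applies. By uniqueness in domains
of dependence, the new potential is $M\cdot X$ on the axis for
$s\le s_0$. Its limit $M\cdot\infty$ is finite, so the new corner is of
type \eqref{eq:F}.

The charge is computed at $(u,v)=(0,1)$, that is, at $s=\theta=\pi/6$.
Take $s_0=\pi/6$, and near this point add $z(\theta-s_0)^2$ to $\E_s$,
with $z\in\mathbb C$ small. Lemma~\ref{lem:complete} applies again. By
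\eqref{eq:ernst}, the $2$-jet of $\E$ at the point is unchanged, and so
are $\E_{UUV}$ and $\E_{UVV}$. Hence $\E_{UUU}$ increases by $z$. Thus
$a_1$ is unchanged, while $a_2$ increases by $z/(2fA)$. By
\eqref{eq:kappa}, the change in $\kappa$ is an invertible real-linear
function of $z$. We can therefore make $\re(\kappa^2)\ne0$ with
arbitrarily small $z$.
\end{proof}

\begin{lemma}[The interior condition]\label{lem:interior}
Condition \textup{(G3)} is open and dense in $\D_1$.
\end{lemma}
\begin{proof}
Fix a datum in $\D_1$. Apply Theorem~\ref{thm:velocity}(3) at the two
past corners. It gives $\delta>0$ and a neighborhood of the datum in
which $\Gamma$ has no zero outside $[\delta,\pi-\delta]$. Openness now
follows from Theorem~\ref{thm:velocity}(1).

For density take $s_0=\delta/4$ and $I=[2s_0,\pi-2s_0]$. Let
$\mathcal U(\theta_0)$ be the transport along \eqref{eq:path}. Near $I$
replace $\E_s$ by $\E_s+2f\varphi$, with $\varphi$ smooth and complex
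valued. This adds $\varphi$ to both $A$ and $B$. Along the path it adds
\[
 -i\bigl(|\lambda|+|\lambda|^{-1}\bigr)S(\varphi)\,d\theta
\]
to $\Omega_w$. By concentrating $\varphi$ near the final point of the
path, we make the first variation of $\mathcal U$ as close as we wish to
$i\,\mathcal US(z)$, for any $z\in\mathbb C$. At a zero of
$\im\mathcal U$ the matrix $\mathcal U$ lies in $SO(2)$. The first
variations of $\im\mathcal U$ therefore span $S(\mathbb C)$.

By compactness, a finite-dimensional real space $\mathcal V$ of functions
$\varphi$ suffices at all zeros in $[\delta,\pi-\delta]$. Then zero is a
regular value of the smooth map
$(\varphi,\theta_0)\mapsto\im\mathcal U$ on a neighborhood of
$\{0\}\times[\delta,\pi-\delta]$ in $\mathcal V\times\mathbb R$. The
target has dimension two, so the zero set has dimension
$\dim\mathcal V-1$, and its projection to $\mathcal V$ has measure zero.
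Choose $\varphi\to0$ outside this projection and apply
Lemma~\ref{lem:complete}. By Lemma~\ref{lem:holonomy}, the resulting data
satisfy (G3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Openness and density follow from Theorem~\ref{thm:chrusciel} and
Lemmas~\ref{lem:corner} and~\ref{lem:interior}.

Take a datum in $\mathcal G$ and an inextendible causal curve in
$(0,\pi)\times\Sigma$. The compact slices of constant $s$ are Cauchy
surfaces, and $|d\theta/ds|\le1$ along the curve. So $\theta$ has a limit
as $s\to0$ and as $s\to\pi$. If such a limit lies in $(0,\pi)$, then (G3)
and Theorem~\ref{thm:velocity}(2) show that the velocity there differs
from one. Hence $\K$ is unbounded by Theorem~\ref{thm:ringstrom}. If the
limit is $0$ or $\pi$, the curve eventually lies in the light cone of a
corner. Then (G1), (G2) and Theorem~\ref{thm:cone} give $|\K|\to\infty$.

A proper $C^2$ extension would contain a timelike curve that starts in
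$(0,\pi)\times\Sigma$ and reaches its boundary. Along that curve $\K$
would be bounded, which we have excluded. Thus the spacetime is
$C^2$-inextendible. It embeds in the MGHD of the datum, and therefore
coincides with it.
\end{proof}

\end{document}
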